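\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\Proj}{\mathbf P}
\newcommand{\Nmin}{N_{\mathrm{min}}}
\newcommand{\Nmax}{N_{\mathrm{max}}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\tnorm}[1]{\vert\!\vert\!\vert #1\vert\!\vert\!\vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\title[The 3d Dirac--Klein--Gordon system]{Well-posedness of the 3d Dirac--Klein--Gordon system in the charge class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We first prove that the Dirac--Klein--Gordon system in three space dimensions is locally well posed in the scale-critical charge class $L^2\times H^{1/2}\times H^{-1/2}$. We then show that the solution is global if the charge is below an absolute constant, whatever the masses and however large the scalar field. In the massless case these solutions scatter. As a consequence, a smooth solution with compactly supported data can first become singular only at finitely many points, each of which absorbs a definite amount of charge.
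\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{A}

This paper concerns the Dirac--Klein--Gordon system on $\R^{1+3}$,
\begin{equation}\label{DKG}
 (\partial_t+\alpha\cdot\nabla)\psi=i(\phi-M)\beta\psi,\qquad
 (-\square+m^2)\phi=\ip{\beta\psi}{\psi},
\end{equation}
with data $(\psi,\phi,\partial_t\phi)(0)=(\psi_0,\phi_0,\phi_1)$. Here $\square=-\partial_t^2+\Delta$, the masses $M,m$ are nonnegative, $\psi$ takes values in $\C^4$, and $\phi$ is real. The Dirac matrices $\alpha^1,\alpha^2,\alpha^3,\beta$ are Hermitian, anticommute, and square to the identity.

The energy of \eqref{DKG} has no sign, so the natural quantity on which to base a global theory is the conserved charge $\int|\psi|^2dx$. The matching data spaces are
$$
 \mathcal H=L^2\times H^{1/2}\times H^{-1/2},\qquad
 \dot{\mathcal H}=L^2\times\dot H^{1/2}\times\dot H^{-1/2},
$$
and the second is invariant under the scaling of the massless system. Two questions arise.
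\begin{enumerate}
\item[(i)] Is \eqref{DKG} locally well posed in $\mathcal H$?
\item[(ii)] Does conservation of charge lead to global existence?
\end{enumerate}
In one and two dimensions the charge is subcritical, and it does lead to global existence \cite{Chadam,GP}. In three dimensions the following was known.

D'Ancona, Foschi and Selberg \cite{DFS} found the full null structure of the system and proved local well-posedness in $H^s\times H^{s+1/2}\times H^{s-1/2}$ for $s>0$, leaving $s=0$ open. Bejenaru and Herr \cite{BH} proved small data scattering for $s>0$ and $0<m<2M$. At $s=0$, small data scattering was obtained under additional angular regularity by Wang \cite{Wang} and by Candy and Herr \cite{CH}. When exactly one mass vanishes, global solutions are known for small, regular and localized data \cite{Zhang,Borges}. Large global solutions are known near the Majorana class, on which the system is linear \cite{CG,CH2}. For $M=0<m$, Cai, Dong, Li and Zhao allow a large scalar field if the spinor is small in weighted norms; see the account in \cite{Borges}, where (i) is recorded as open.

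We answer (i) affirmatively, and we answer (ii) affirmatively for charge below an absolute constant.

Our starting point is Selberg's work \cite{Selberg} on bilinear $L^2$ estimates. It was written for the Maxwell--Dirac system, where it likewise gives well-posedness for every $s>0$ \cite{DFS2}. Such estimates are sharp on a single dyadic block, and the difficulty at $s=0$ is to sum the blocks. The main theme of \cite{Selberg}, that a product of waves improves when its output is confined to a thin slab, reappears here in Lemma \ref{slab}.

We use $\lesssim$, $\sim$ and $\ll$ in the usual way. The letter $\epsilon$ denotes an arbitrarily small positive number, on which implicit constants may depend. Constants $C$ in exponents are absolute. We write $\norm{\cdot}$ for the norm of $L^2(\R^3)$, $\norm{\cdot}_p$ for that of $L^p_tL^2_x$, and
$$
 [x]=\min(x,1/x)\qquad(x>0).
$$
The parameters $N,L,\rho$ are dyadic. A function has \emph{frequency} $N$ if its spatial Fourier transform is supported in $N/2\le|\xi|\le2N$. The $P_N$ are smooth Littlewood--Paley projections, and $\Proj_A$ is the sharp Fourier restriction to a set $A$. Time intervals are closed on the left and open on the right, unless stated otherwise.

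\section{Main results}\label{B}

We state the results for positive times; negative times are treated in the same way.

\subsection{Local well-posedness}

The space $X\subset L^\infty_tL^2_x$ below is defined in section \ref{F}.

\begin{theorem}\label{local}
Let $M,m\ge0$. For all data in $\mathcal H$, the system \eqref{DKG} has a unique maximal solution
$$
 (\psi,\phi,\partial_t\phi)\in C([0,T^*);\mathcal H),\qquad 0<T^*\le\infty,
$$
such that $\one_{[0,T)}\psi\in X$ for every $T<T^*$. The charge is conserved. For $T<T^*$, the solution map is smooth from a neighborhood of the data into $C([0,T];\mathcal H)$. If the spatial derivatives of the data up to some order belong to $\mathcal H$, this persists on $[0,T^*)$.

If $M=m=0$, the same holds with $\dot{\mathcal H}$ in place of $\mathcal H$.
\end{theorem}

The proof is given in section \ref{G}.

\subsection{Global well-posedness and scattering}

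\begin{theorem}\label{global}
There is an absolute constant $\varepsilon_0>0$ such that $T^*=\infty$ in Theorem \ref{local} whenever $\norm{\psi_0}\le\varepsilon_0$.

If in addition $M=m=0$ and the data are in $\dot{\mathcal H}$, then the solution scatters: its distance in $\dot{\mathcal H}$ from some solution of the free Dirac and wave equations tends to zero as $t\to\infty$.
\end{theorem}

The threshold depends neither on $(\phi_0,\phi_1)$ nor on the masses, and no decay or angular regularity is assumed. As far as we know, the global existence statement is new even for data in $C_c^\infty$. Since only the charge has to be small, the theorem can be localized to give information on arbitrary solutions.

\begin{corollary}\label{blowup}
Suppose the data are in $C_c^\infty$ and $T^*<\infty$. Call $x$ singular if the solution does not extend smoothly up to time $T^*$ near $x$. Then the number of singular points is at least one and at most $\norm{\psi_0}^2/\varepsilon_0^2$, and each of them satisfies
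$$
 \int_{|y-x|<T^*-t}|\psi(t,y)|^2\,dy\ge\varepsilon_0^2\qquad(0\le t<T^*).
$$
\end{corollary}

Both results are proved in section \ref{H}. We do not decide whether singularities occur for large charge. Nor do we treat asymptotics for positive masses, or the Maxwell--Dirac system.

\subsection{An a priori estimate for the scalar field}

For a bounded time interval $S$, let
\begin{equation}\label{chi}
 \chi_S(t)=\int_{S\cap(-\infty,t)}\frac{\sin((t-s)|D|)}{|D|}\ip{\beta\psi}{\psi}(s)\,ds
\end{equation}
be the wave emitted during $S$. At critical regularity the local existence time depends on more than the norm of the data, and the norm of $\phi$ is not controlled by any conservation law. Theorem \ref{global} therefore needs an additional ingredient.

\begin{theorem}\label{apriori}
Consider any solution from Theorem \ref{local}. If $S\subset[0,T)$ with $T<T^*$, and $t>\sup S$, then
$$
 \norm{\chi_S(t)h}\lesssim\norm{\psi_0}^2\Bigl(\int_S\frac{ds}{(t-s)^2}\Bigr)^{1/2}\mu^{1/2}\norm h
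$$
for all $\mu>0$ and all $h$ with $\supp\widehat h\subset\{|\xi|\le\mu\}$.
\end{theorem}

This is proved in section \ref{H} from the flux of charge through light cones. The use of a flux inside Kirchhoff's formula is classical; see for example \cite{EM}.

\subsection{Outline of the proof}

We work with functions of bounded quadratic variation \cite{KoT,HHK}. There are three main steps.

In section \ref{D} we fix three frequencies and sum over the angles. We decompose each wave according to the level sets of its Fourier transform. A given angle is seen essentially by only one level set of each wave, so H\"older's inequality sums the angles. This mechanism comes from the endpoint and refined Strichartz estimates \cite{KeT,Ramos}. We also use the bilinear cone estimate \cite{Wolff,Tao}. Estimates of that type were brought to \eqref{DKG} in \cite{CH}.

The resulting bound has no gain in the ratio of the frequencies when two high-frequency waves produce a low-frequency spinor. In section \ref{E} we show that the gain is recovered when this spinor interacts again. The reason is that, near a null hyperplane in Fourier space, the Dirac equation can be solved for half of the spinor by dividing by the transverse frequency. The space $X$ of section \ref{F} records this gain.

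Finally, in section \ref{H} we divide the lifespan into intervals on which $\psi$ is almost free. On a suitably chosen interval, Theorem \ref{apriori} shows that all waves emitted earlier have a small total effect. It follows that there are only finitely many intervals.

\section{General setup}\label{C}

\subsection{Waves and profiles}

A \emph{half-wave} of sign $s=\pm1$ is a function $e^{ist|D|}f$. Its spacetime frequencies have the form $\tau(1,e)$, where $\tau=s|\xi|$ and $e=s\xi/|\xi|$. We call $e$ the \emph{direction}. For $\omega\in\mathbb S^2$, the orthogonal projections $\Pi(\omega)=\frac12(I+\alpha\cdot\omega)$ satisfy
\begin{equation}\label{Pi}
 \beta\Pi(\omega)=\Pi(-\omega)\beta,\qquad
 \Pi(-\omega)\Pi(e)=\tfrac12\Pi(-\omega)\,\alpha\cdot(e-\omega).
\end{equation}
Set
$$
 U(t)=e^{-t\alpha\cdot\nabla}=\sum_{s=\pm1}e^{ist|D|}\,\Pi(-sD/|D|),\qquad
 \Phi(t)f=\re\bigl(|D|^{-1/2}e^{-it|D|}f\bigr).
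$$
The functions $\Phi f$ with $f\in L^2$ are the real free waves with data in $\dot H^{1/2}\times\dot H^{-1/2}$. If $\psi=U(t)v(t)$ or $\phi=\Phi(t)v(t)$, we call $v$ a \emph{profile}. As observed in \cite{DFS}, both equations in \eqref{DKG} are governed by one form, which in our notation is
$$
 \mathcal T(v_0,v_1,v_2)=\iint\Phi v_0\,\ip{\beta Uv_1}{Uv_2}\,dx\,dt.
$$
It is trilinear over $\R$, and $|\mathcal T|$ is symmetric in $v_1,v_2$.

\subsection{Quadratic variation}

Let $V$ be the space of right-continuous $v\colon\R\to L^2$ with
$$
 \norm v_V=\norm v_\infty+\sup_{t_0<\dots<t_n}\Bigl(\sum_l\norm{v(t_l)-v(t_{l-1})}^2\Bigr)^{1/2}<\infty.
$$
An \emph{$n$-step function} is a sum of at most $n$ terms $\one_J(t)f_J$, with disjoint intervals $J$ and $\norm{f_J}\le1$. Its $V$ norm is $O(n^{1/2})$. Let $Q_{\le L}$ be a smooth even cutoff to time frequencies $\lesssim L$, and let $Q_L=Q_{\le L}-Q_{\le L/2}$. We recall three standard facts \cite{KoT,HHK}.

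First, suppose $\norm v_V\le1$. Sampling $v$ each time it has moved by $n^{-1/2}$ gives an $O(n)$-step function $v'$ with
\begin{equation}\label{sample}
 \norm{v'}_V\lesssim1,\qquad\norm{v-v'}_\infty\le n^{-1/2}.
\end{equation}
Taking differences, we obtain, with $\nu=\norm v_\infty$,
\begin{equation}\label{steps}
 v=C\sum_{2^{-l}\lesssim\nu}2^{-l}v^{(l)},\qquad\text{$v^{(l)}$ an $O(4^l)$-step function}.
\end{equation}
Second,
\begin{equation}\label{mod}
 \norm{Q_Lv}_2\lesssim L^{-1/2}\norm v_V,\qquad
 \norm{Q_Lv}_p\lesssim(n/L)^{1/p}\quad\text{for $n$-step $v$}.
\end{equation}
Third, the $V$ norm of $\int_{-\infty}^tG\,ds$ is at most a constant times the supremum of $|\int\ip Gv\,dt|$ over step functions $v$ of bounded support with $\norm v_V\le1$. We refer to this as \emph{duality}.

A \emph{$\rho$-atom} is a function whose Fourier transform is bounded by $1/\rho$ and supported in a set of measure at most $\rho^2$. By \cite[Lemma 5.1]{KeT}, every $f\in L^2$ can be written as
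\begin{equation}\label{atoms}
 f=\sum_\rho c_\rho f_\rho,\qquad c_\rho\ge0,\qquad\sum_\rho c_\rho^2\lesssim\norm f^2,
\end{equation}
where the $f_\rho$ are $\rho$-atoms with disjoint Fourier supports inside that of $f$. An \emph{$(n,\rho)$-atom} is an $n$-step function whose values are $\rho$-atoms.

\begin{lemma}\label{envelope}
Let $\norm v_V\le1$ and $\nu=\norm v_\infty$. Then $v=\sum_\iota c_\iota v_\iota$, where $c_\iota\ge0$, $v_\iota$ is an $(n_\iota,\rho_\iota)$-atom, and
$$
 \Bigl\Vert\sum_\iota c_\iota n_\iota^a\,[\rho_\iota/L^{1/2}]^\delta\Bigr\Vert_{\ell^{1/a}_L}\lesssim_{a,\delta}\nu^{1-2a}
 \qquad(0<a<\tfrac12,\ \delta>0).
$$
The series converges uniformly, as an iterated sum. If $v$ is constant, or supported in an interval, then so are the $v_\iota$.
\end{lemma}

This is proved in section \ref{I}.

\subsection{Estimates for free waves}

Let $u_j=e^{is_jt|D|}f_j$ have frequency $N_j$. The standard bilinear estimate (\cite{FK}; see \cite[Example 1.3 and Remark 1.2]{Selberg}) is
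\begin{equation}\label{L2}
 \norm{\Proj_{|\xi|\lesssim N}(u_1u_2)}_2\lesssim
 \bigl(\min(N,N_1,N_2)\min(N_1,N_2)\bigr)^{1/2}\norm{f_1}\norm{f_2}.
\end{equation}
If $s_1=s_2$, the constant improves to $\min(N,N_1,N_2)$. If $\widehat{f_1}$ is supported in a cube of side $\mu\lesssim N_1$, then (\cite{KlT}; see \cite[Theorem 4.1]{Selberg})
\begin{equation}\label{L4}
 \norm{u_1}_{L^4(\R^{1+3})}\lesssim(\mu N_1)^{1/4}\norm{f_1}.
\end{equation}
We also need the following form of the bilinear cone estimate, derived in section \ref{I}.

\begin{lemma}\label{wolff}
Suppose $R^{-1}\le N_1,N_2\le R$, and that the directions of $u_1,u_2$ lie in two sets of diameter $\lesssim\gamma$ at distance $\sim\gamma$. Then
$$
 \norm{u_1u_2}_{5/3}\lesssim R^C\gamma^{-1/5}\norm{f_1}\norm{f_2}.
$$
\end{lemma}

By a \emph{Whitney decomposition} we mean a partition of the pairs of distinct directions into products of such sets, with $\gamma$ dyadic. For fixed $\gamma$, each direction occurs in $O(1)$ of the products.

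\section{The dyadic trilinear estimates}\label{D}

Let $v_j$ have frequency $N_j$, for $j=0,1,2$. We assume that each $v_j$ is constant or has bounded support in time, and that at least one has bounded support. Write $\Nmin,\Nmax$ for the smallest and largest frequency, and set
$$
 \Nmin^{12}=\min(N_1,N_2),\qquad r=r(N_0,N_1,N_2)=\Nmin/\Nmax.
$$
We may assume that the two largest frequencies are comparable, since otherwise $\mathcal T=0$. Then $N_0\Nmin^{12}\sim\Nmin\Nmax$. Throughout, $\{i,j,k\}=\{0,1,2\}$.

Call the index $k$ \emph{exceptional} if $k\in\{1,2\}$ and $N_k\ll\Nmax$. At most one index is exceptional. Put $c=1/60$ and
$$
 r_k=1\quad\text{if $k$ is exceptional},\qquad r_k=r^c\quad\text{otherwise}.
$$

\begin{theorem}\label{tri}
If $\norm{v_j}_V\le1$ and $\nu_j=\norm{v_j}_\infty$ for $j=0,1,2$, then
$$
 |\mathcal T(v_0,v_1,v_2)|\lesssim r^{-\epsilon}\sum_kr_k(\nu_i\nu_j)^{1/3},
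$$
where the sum is over those $k$ for which $v_k$ is not constant.
\end{theorem}

In particular, for a bounded interval $J$ and $f_0,f_1,f_2$ of norm one,
\begin{equation}\label{free}
 |\mathcal T(\one_Jf_0,f_1,f_2)|\lesssim r^{c-\epsilon}.
\end{equation}

The second estimate is adapted to Theorem \ref{apriori}. For a bounded interval $I$, let $3I$ be the concentric interval of triple length. Consider the condition
\begin{equation}\label{weak}
 \norm{\phi(t)h}\le B|I|^{-1/2}\mu^{1/2}\norm h\qquad
 \bigl(t\in3I,\ \mu>0,\ \supp\widehat h\subset\{|\xi|\le\mu\}\bigr).
\end{equation}
It is invariant under spatial translations, so it passes from $\phi$ to $P_N\phi$, up to a constant. From now on $\sigma=1/100$.

\begin{theorem}\label{tri2}
Let $0<B\le A$. Suppose $v_0$ is constant with norm at most $A$, and $\phi=\Phi v_0$ satisfies \eqref{weak}. If $v_1,v_2$ are supported in $I$ and have $V$ norm at most one, then
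$$
 |\mathcal T(v_0,v_1,v_2)|\lesssim r^{-\epsilon}A^\sigma B^{1-\sigma}.
$$
\end{theorem}

Both statements are scale invariant, so we take $\Nmax=1$ in the proofs.

\subsection{The null structure}

Split each of $\phi=\Phi v_0$, $Uv_1$ and $\overline{Uv_2}$ according to the sign $s_j$. Let $\tau_j(1,e_j)$ be the corresponding points of the cone, so that $\sum\tau_je_j=\sum\xi_j=0$, and put $\Omega=\sum\tau_j$. By \eqref{Pi}, the spinors interact through the matrix $\frac12\Pi(-e_2)\,\alpha\cdot(e_1-e_2)\beta$. Hence $\mathcal T$ is a finite sum of scalar forms, each having as its symbol a component of
$$
 e^{it\Omega}|\xi_0|^{-1/2}(e_1-e_2).
$$
Squaring $\tau_ie_i+\tau_je_j=-\tau_ke_k$ gives
\begin{equation}\label{angle}
 \tau_i\tau_j|e_i-e_j|^2=\Omega(\Omega-2\tau_k).
\end{equation}

Suppose that the three profiles have time frequencies $O(L)$. Then only $|\Omega|\lesssim L$ contributes, and \eqref{angle} implies
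$$
 |e_1-e_2|\lesssim\gamma_L:=\min\bigl(1,(L/\Nmin^{12})^{1/2}\bigr).
$$
Partition $\mathbb S^2$ into caps of diameter $\gamma_L$, and discard the pairs of caps which are too far apart to contribute. On each remaining pair $\kappa$, write $e_1-e_2=(e_1-\omega)-(e_2-\omega)$ with $\omega$ in the first cap. This expresses $\mathcal T$ as a sum of $O(1)$ terms
\begin{equation}\label{caps}
 \gamma_L\sum_\kappa\iint\phi\,u_1^\kappa u_2^\kappa\,dx\,dt.
\end{equation}
Here $u_1^\kappa,u_2^\kappa$ are obtained from components of $Uv_1,\overline{Uv_2}$ of fixed signs by bounded spatial multipliers, whose supports have bounded overlap in $\kappa$. Note that
$$
 \gamma_L(\Nmin^{12})^{1/2}\le q_LL^{1/2},\qquad\text{where }q_L=\min(1,L^{-1/2}).
$$

\subsection{Estimates at a single modulation}

Define
\begin{align*}
 \mathcal T_{L,0}&=\mathcal T(Q_Lv_0,Q_{\le L}v_1,Q_{\le L}v_2),\\
 \mathcal T_{L,1}&=\mathcal T(Q_{\le L/2}v_0,Q_Lv_1,Q_{\le L}v_2),\\
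 \mathcal T_{L,2}&=\mathcal T(Q_{\le L/2}v_0,Q_{\le L/2}v_1,Q_Lv_2).
\end{align*}
Let $v_i,v_j$ be $n_i$- and $n_j$-step functions. We claim that
\begin{align}
 \label{S1}|\mathcal T_{L,k}|&\lesssim q_L(n_in_j)^{1/4}\norm{v_k}_V,\\
 \label{S2}|\mathcal T_{L,k}|&\lesssim r^{1/2}n_in_j\norm{v_k}_V\qquad\text{if $k$ is not exceptional}.
\end{align}
If $L\ll\Nmin$ and each $v_l$ is an $(n_l,\rho_l)$-atom, we claim further that
\begin{align}
 \label{S3}|\mathcal T_{L,k}|&\lesssim r^{-C}n_in_jn_k^{2/5},\\
 \label{S4}|\mathcal T_{L,k}|&\lesssim r^{-C}n_in_jn_k\min_l\,[\rho_l/L^{1/2}].
\end{align}

\subsubsection*{Proof of \eqref{S1}}
In \eqref{caps}, cut the three factors into frequency cubes of side $\Nmin$. The factor of lowest frequency meets $O(1)$ cubes, and the cubes of the other two determine each other up to $O(1)$ choices. At fixed time, put the factors $i,j$ in $L^4_x$ and the factor $k$ in $L^2_x$, and sum over caps and cubes by the Cauchy--Schwarz inequality.

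By \eqref{L4} and Minkowski's inequality, the pieces of a unit half-wave of frequency $N_i$ have $L^4_t\ell^2L^4_x$ norm $O((\Nmin N_i)^{1/4})$. An $n_i$-step profile costs an additional factor $n_i^{1/4}$. The operators $Q_{\le L}$ are harmless, since they average time translates of the profile. If $h$ denotes the profile in position $k$, we conclude that \eqref{caps} is at most a constant times
\begin{equation}\label{S0}
 \gamma_LN_0^{-1/2}(\Nmin\Nmax)^{1/2}(n_in_j)^{1/4}\norm h_2
 \lesssim q_LL^{1/2}(n_in_j)^{1/4}\norm h_2.
\end{equation}
With $h=Q_Lv_k$, this and \eqref{mod} give \eqref{S1}. We remark that if the time integral in \eqref{caps} is restricted to a set, then so is the norm of $h$ in \eqref{S0}.

\subsubsection*{Proof of \eqref{S2}}
Expand $v_i,v_j$ into steps and absorb the bounded scalar factors $Q_{\le L}\one_J$ or $Q_{\le L/2}\one_J$ into position $k$. This leaves $n_in_j$ terms. Each has unit free waves in positions $i,j$, and in position $k$ a profile $h$ of time frequency $O(L)$ with $\norm{h(t)}\lesssim\norm{Q_Lv_k(t)}$. We take absolute values of the Fourier transforms and apply \eqref{L2}. It suffices to check that the size of the symbol, times the constant in \eqref{L2}, is $O((rL)^{1/2})$.

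If $N_k\sim\Nmax$, this product is $O(N_0^{-1/2}\gamma_L\Nmin)$, as required. Otherwise $k=0$ and $N_0\ll N_1\sim N_2$. If $s_1\neq s_2$, then $|\Omega-2\tau_0|\lesssim N_0$, so $|e_1-e_2|\lesssim(LN_0)^{1/2}/N_1$ by \eqref{angle}, and the product is $O((LN_0/N_1)^{1/2})$. If $s_1=s_2$, then $L\gtrsim N_1$, and the improved form of \eqref{L2} gives $N_0^{1/2}\lesssim(rL)^{1/2}$.

\subsubsection*{Proof of \eqref{S3}}
Since $|\Omega|\ll\Nmin$, \eqref{angle} shows that all three distances $|e_l-e_{l'}|$ are comparable to $|\Omega|^{1/2}$, up to factors $r^{\pm C}$. Make the same reduction as above, followed by a Whitney decomposition of $(e_i,e_j)$. Only scales $\gamma\lesssim r^{-C}L^{1/2}$ occur.

On a piece of scale $\gamma$, all three directions may be restricted to within $O(r^{-C}\gamma)$ of some $\omega$. Separating $e_1-e_2$ as before gains a factor $r^{-C}\gamma$. Lemma \ref{wolff} and the Cauchy--Schwarz inequality over the pieces give the bound
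$$
 r^{-C}\sum_{\gamma\lesssim r^{-C}L^{1/2}}\gamma^{4/5}\norm h_{5/2}\lesssim r^{-C}L^{2/5}(n_k/L)^{2/5}.
$$

\subsubsection*{Proof of \eqref{S4}}
Expand all three profiles into steps. Since $\norm{Q_L\one_J}_{L^1(\R)}\lesssim1/L$, each time integral is $O(1/L)$. It vanishes unless all the directions are within $\gamma\sim r^{-C}L^{1/2}$ of each other. Decompose into sectors of aperture $\gamma$. On such a sector, the Fourier transform of a $\rho$-atom has $L^1$ norm
$$
 \lesssim\min(\rho,\gamma^2/\rho)=\gamma[\rho/\gamma].
$$
Use this for the factor $l$, and use Young's inequality and orthogonality for the other two. Each term is then $O(r^{-C}L^{-1}\gamma^2[\rho_l/\gamma])$, which proves \eqref{S4}.

\subsection{Proof of Theorem \ref{tri}}

By \eqref{steps}, the bound \eqref{S0} holds for $v_i,v_j$ in the unit ball of $V$, without the factor $(n_in_j)^{1/4}$. Choosing $k$ so that $v_k$ has bounded support, we see that $\mathcal T(Q_{\le L}v_0,Q_{\le L}v_1,Q_{\le L}v_2)\to0$ as $L\to0$. The same expression tends to $\mathcal T$ as $L\to\infty$. Hence $\mathcal T=\sum_{L,k}\mathcal T_{L,k}$, where $\mathcal T_{L,k}=0$ if $v_k$ is constant.

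Take the geometric mean of \eqref{S1} and \eqref{S2}, with weight $1/30$ on the latter, or just use \eqref{S1} if $k$ is exceptional. This gives
\begin{equation}\label{S5}
 |\mathcal T_{L,k}|\lesssim r_kq_L^{1/2}(n_in_j)^{3/10}\norm{v_k}_V.
\end{equation}
By \eqref{steps}, the range $L\gtrsim\Nmin$ therefore contributes $O(r_k\log(2/r)(\nu_i\nu_j)^{2/5})$.

For $L\ll\Nmin$ and atoms, take the geometric mean of \eqref{S5}, \eqref{S3} and \eqref{S4}, with weights $1-33\delta$, $30\delta$ and $3\delta$. For all sufficiently small $\delta>0$ we get
\begin{equation}\label{S6}
 |\mathcal T_{L,k}|\lesssim r_kr^{-C\delta}\,n_k^{1/2-\delta}(n_in_j)^{1/3}\prod_{l=0}^2[\rho_l/L^{1/2}]^\delta.
\end{equation}
Now decompose the three given profiles by Lemma \ref{envelope}. Then $|\mathcal T_{L,k}|$ is at most $r_kr^{-C\delta}$ times a product of three sequences in $L$. Two of them have $\ell^3$ norms $O(\nu_i^{1/3})$ and $O(\nu_j^{1/3})$, and the third is bounded in $\ell^{1/(1/2-\delta)}$. Since $\frac23+\frac12-\delta\ge1$, H\"older's inequality sums the product. Choosing $\delta$ small in terms of $\epsilon$ completes the proof.

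\subsection{Proof of Theorem \ref{tri2}}

Choose a dyadic $\Lambda$ with $\Lambda|I|\sim(A/B)^\sigma$, and write
$$
 \mathcal T=\mathcal T(v_0,Q_{\le\Lambda}v_1,Q_{\le\Lambda}v_2)+\sum_{L>\Lambda}(\mathcal T_{L,1}+\mathcal T_{L,2}).
$$
Represent each term as in \eqref{caps}. Let $\{j,k\}=\{1,2\}$, and let $h$ be $Q_Lv_k$, or $Q_{\le\Lambda}v_k$ in the first term, where we put $L=\Lambda$.

On $3I$ we apply \eqref{weak} to the spinor of lower frequency. This part is at most a constant times $q_LL^{1/2}B\norm h_2\norm{v_j}_\infty$. Outside $3I$ we use \eqref{S0}. Since the kernels of the $Q$'s decay rapidly,
$$
 AL^{1/2}\norm{\one_{\R\setminus3I}\,h}_2\lesssim A(L|I|)^{-1/\sigma}\norm{v_k}_\infty\lesssim B\norm{v_k}_\infty.
$$
Thus the first term is $O(B(\Lambda|I|)^{1/2})$, which is acceptable. Moreover, for $n_j$-step $v_j$,
\begin{equation}\label{S7}
 |\mathcal T_{L,k}|\lesssim Bq_Ln_j^{1/4}\norm{v_k}_V\qquad(L>\Lambda).
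\end{equation}
So the range $L\gtrsim\Nmin$ contributes $O(B\log(2/r))$.

For $L\ll\Nmin$, let $v_1,v_2$ be atoms and sum \eqref{S6} over the atoms of $v_0$. This replaces the factors involving $v_0$ by $AE_L$, where $\norm E_{\ell^3}\lesssim1$. The geometric mean with \eqref{S7} gives
$$
 |\mathcal T_{L,k}|\lesssim r^{-C\delta}A^\sigma B^{1-\sigma}E_L^\sigma\prod_{l=1,2}n_l^{1/2-\sigma\delta}[\rho_l/L^{1/2}]^{\sigma\delta}.
$$
We conclude by Lemma \ref{envelope} and H\"older's inequality, since $\sigma/3+1-2\sigma\delta\ge1$ for $\delta\le1/6$.

\section{The quadrilinear estimate}\label{E}

For a profile $v$ of frequency $N$, define
$$
 y_{N_0,N_1}(v)=\sup|\mathcal T(\one_Jf,g,v)|.
$$
The supremum is over bounded intervals $J$ and over $f,g$ of norm at most one and frequencies $N_0,N_1$. We write $G=\Phi f\,\beta Ug$ for the source generated by such a pair. Primes refer to a second pair.

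\begin{theorem}\label{quad}
Let $r=r(N_0,N_1,N)$ and $r'=r(N_0',N_1',N)$. For any bounded interval $J'$, the profile
$$
 w(s)=P_N\int_{J'\cap(s,\infty)}U(-t)G'(t)\,dt
$$
satisfies
\begin{equation}\label{w}
 \norm w_V\lesssim(r')^{-\epsilon},\qquad\norm w_\infty\lesssim(r')^{c/4},\qquad y_{N_0,N_1}(w)\lesssim(rr')^{c/4}.
\end{equation}
\end{theorem}

The point is that the last bound holds also in the exceptional case. It rests on the following anisotropic estimate, which is in the spirit of \cite[Theorem 2.1]{Selberg} and is proved in section \ref{I}. Given $\omega\in\mathbb S^2$, let $\xi_\perp$ be the component of $\xi$ orthogonal to $\omega$, and set
$$
 \Sigma(\omega,\theta,L)=\{(\tau,\xi)\colon|\xi|\sim1,\ |\xi_\perp|\sim\theta,\ |\tau-\omega\cdot\xi|\lesssim L\}.
$$

\begin{lemma}\label{slab}
If $L\ll\theta^2\lesssim1$, then $\norm{\Proj_{\Sigma(\omega,\theta,L)}\Pi(-\omega)G}_2\lesssim L^{1/2}$.
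\end{lemma}

From it we shall deduce the next lemma.

\begin{lemma}\label{gain}
Let $z$ have frequency $1$ and solve $(\partial_t+\alpha\cdot\nabla)z=P_1G$ on $\R^{1+3}$, where $G=0$ is allowed. Put $H=1+\norm{U(-t)z}_V$. If $N_0'\sim N_1'\sim\lambda\gg1$, then for every bounded interval $J$,
$$
 \Bigl|\int_J\int\ip z{G'}\,dx\,dt\Bigr|\lesssim\lambda^{-1/4}H.
$$
\end{lemma}

\subsection{Proof of Theorem \ref{quad}}

The first two bounds in \eqref{w} follow from Theorem \ref{tri}, duality and \eqref{free}. For the third, scale to $N=1$. We have to estimate
$$
 \iint\one_J(s)\one_{J'}(t)\ip{U(t-s)P_1G(s)}{G'(t)}_{L^2}\,ds\,dt
$$
over $s<t$. The argument applies equally to $s>t$, so we may assume $r'\le r$ by symmetry. It is then enough to obtain $O((r')^{c/2})$.

Let $z(t)$ be the integral of $\one_J(s)U(t-s)P_1G(s)$ in $s$. Its profile has $V$ norm $O(r^{-\epsilon})$. If the last index is not exceptional for $(N_0',N_1',1)$, then Theorem \ref{tri}, with the first two profiles constant, gives $O((r')^{c-2\epsilon})$.

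Otherwise, split $J'$ at the endpoints of $J$. On each piece, $z$ agrees with a solution on $\R^{1+3}$ whose source is $P_1G$ or zero. This solution has $H\lesssim r^{-\epsilon}$, since the $V$ bound is uniform in $J$. Lemma \ref{gain} then gives $O((r')^{1/4-\epsilon})$.

\subsection{Proof of Lemma \ref{gain}}

We may assume that both factors in $G'$ are half-waves. If their signs agree, then $G'$ has time frequency $\sim\lambda$, and \eqref{mod} and \eqref{L2} give $O(\lambda^{-1/2}H)$. So assume that the signs differ.

\subsubsection*{Reduction to slabs}
Make a Whitney decomposition of the two directions $e_0,e_1$. Let $G'_\kappa$ be a piece of scale $\gamma$, with data $f'_\kappa,g'_\kappa$, and let $\omega$ be one of its directions. The output frequency is $(\tau,\xi)=\tau_0(1,e_0)+\tau_1(1,e_1)$, so
$$
 |\tau|\le|\xi|,\qquad\xi=\tau e_0+\tau_1(e_1-e_0).
$$
Only $|\xi|\sim1$ matters. It follows that $\theta:=\lambda\gamma\lesssim1$, and that the output lies in
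$$
 \Sigma_\kappa=\Sigma(\omega,\theta,d),\qquad d=\lambda\gamma^2=\theta^2/\lambda.
$$
Let $\Gamma_\kappa$ be the $L^2$ norm over $|\xi|\sim1$ of the product of the two half-waves, after the Fourier transforms of their data have been replaced by their absolute values. By \eqref{Pi}, applying $\Pi(-\omega)$ to $G'_\kappa$ gains a factor $\gamma$. Hence this piece contributes $O(Z_\kappa\Gamma_\kappa)$, where
$$
 Z_\kappa=\norm{\Proj_{\Sigma_\kappa}\Pi(\omega)(\one_Jz)}_2+\gamma\norm{\Proj_{\Sigma_\kappa}(\one_Jz)}_2.
$$
We claim that, for each fixed $\theta$,
\begin{equation}\label{Z}
 \norm{Z_\kappa}_{\ell^2_\kappa}\lesssim\lambda H,\qquad\sup_\kappa Z_\kappa\lesssim\lambda^{-1/3}H.
\end{equation}

\subsubsection*{Proof of \eqref{Z}}
Write $z=z_++z_-$ according to the sign $s$, and let $e=s\xi/|\xi|$. On $\Sigma(\omega,\theta,L)$ with $L\ll\theta^2$ we have $|\tau-s|\xi||\sim|\omega-e|^2$, and this quantity is comparable either to $\theta^2$ or to $1$. By \eqref{Pi}, the spacetime Fourier transform satisfies there
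\begin{equation}\label{point}
 |\Pi(\omega)\widehat z|+\theta|\widehat z|\lesssim\sum_s\bigl|\tau-s|\xi|\bigr|^{1/2}|\widehat{z_s}|.
\end{equation}
By \eqref{mod}, each term on the right has $L^2$ norm $O(H)$ on these two ranges of modulation. The same holds for $\one_Jz$. Since the sets $\Sigma_\kappa$ have overlap $O(\lambda^2)$, the first bound in \eqref{Z} follows. We also see that the second term of $Z_\kappa$ is $O(H\gamma/\theta)=O(H/\lambda)$.

For the first term, put
$$
 \zeta(t,x)=\Pi(\omega)\Proj_{|\xi_\perp|\sim\theta}\,z(t,x-t\omega),
$$
whose time frequency is $\tau-\omega\cdot\xi$. We apply $\Pi(-\omega)$ to the equation for $z$, using
$$
 \Pi(-\omega)(\tau+\alpha\cdot\xi)=(\tau-\omega\cdot\xi)\Pi(-\omega)+(\alpha\cdot\xi_\perp)\Pi(\omega).
$$
This gives
$$
 |\xi_\perp|\,|\Pi(\omega)\widehat z|\lesssim|\Pi(-\omega)\widehat G|+|\tau-\omega\cdot\xi|\,|\widehat z|.
$$
By Lemma \ref{slab} and \eqref{point}, we obtain
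\begin{equation}\label{zeta1}
 \norm{Q_{\le L}\zeta}_2\lesssim\theta^{-1}(L^{1/2}+HL/\theta)\lesssim HL^{1/2}/\theta\qquad(L\ll\theta^2).
\end{equation}

Next we show that for all $L$,
\begin{equation}\label{zeta2}
 \norm{Q_L\zeta}_\infty\lesssim H\min(L/\theta,L^{1/2}).
\end{equation}
For $L\ll\theta^2$ this follows from \eqref{zeta1} and Bernstein's inequality in $t$. For $L\gtrsim1$ it is trivial. In between, the part of $z_s$ with $|\omega-e|\sim\theta$ contributes $O(\theta H)$ by \eqref{Pi}. The part with $|\omega-e|\sim1$ has $|\tau-s|\xi||\sim1$, so it contributes $O(L^{1/2}H)$ by \eqref{mod} and Bernstein's inequality.

If $L\gg d$ and $|\tau|\lesssim d$, then $e^{-it\tau}Q_L\zeta$ has time frequency $\sim L$. Its integral over $J$ therefore has norm $O(L^{-1}\norm{Q_L\zeta}_\infty)$. By Plancherel's theorem, \eqref{zeta1} and \eqref{zeta2}, the first term of $Z_\kappa$ is at most a constant times
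$$
 \frac{Hd^{1/2}}\theta+Hd^{1/2}\sum_{L\gg d}\min(\theta^{-1},L^{-1/2})\lesssim H\lambda^{-1/2}\log\lambda.
$$
This proves \eqref{Z}.

\subsubsection*{Summation}
By \eqref{L2}, $\Gamma_\kappa\lesssim\norm{f'_\kappa}\norm{g'_\kappa}$. Hence $\sum_\kappa\Gamma_\kappa\lesssim1$ for each $\theta$.

Suppose now that $f'$ is a $\rho$-atom. Then $\norm{f'_\kappa}\lesssim\lambda^C\theta/\rho$. Also, $\widehat{f'_\kappa}$ has $L^1$ norm $O(\rho\norm{f'_\kappa})$, which bounds the product in $L^\infty_tL^2_x$. Interpolating this bound with Lemma \ref{wolff}, we get
$$
 \Gamma_\kappa\lesssim\lambda^C(\rho/\theta)^{1/6}\norm{f'_\kappa}\norm{g'_\kappa}.
$$
Together these estimates give $\norm{\Gamma_\kappa}_{\ell^2_\kappa}\lesssim\lambda^C[\rho/\theta]^{1/6}$. The same holds if instead $g'$ is a $\rho$-atom.

If $f',g'$ are $\rho_0$- and $\rho_1$-atoms, then by \eqref{Z} the scale $\theta$ contributes at most a constant times
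$$
 H\min\bigl(\lambda^{-1/3},\lambda^C[\rho_0/\theta]^{1/6},\lambda^C[\rho_1/\theta]^{1/6}\bigr)
 \le H\lambda^{-1/4}[\rho_0/\theta]^\delta[\rho_1/\theta]^\delta,
$$
for an absolute $\delta>0$. For general $f',g'$ we use \eqref{atoms}, and sum in $\rho_0,\rho_1,\theta$ by the Young and Cauchy--Schwarz inequalities.

\section{The iteration space}\label{F}

For a profile $v$ of frequency $N$, set
$$
 \norm v_Y=\norm v_\infty+\sup_{N_0,N_1}r(N_0,N_1,N)^{-c/56}\,y_{N_0,N_1}(v),\qquad
 \tnorm v=\norm v_V^{1-\sigma}\norm v_Y^\sigma.
$$
Let $\norm v_{X_N}$ be the infimum of $\sum_l\tnorm{v_l}$ over all representations $v=\sum_lv_l$ by profiles of frequency $N$. Since $\tnorm v\ge\norm v_\infty$, this defines a Banach space. For spinors $\psi\in L^\infty_tL^2_x$ and scalar profiles $v$, define the Banach spaces $X$ and $W$ by
$$
 \norm\psi_X^2=\sum_N\norm{P_NU(-t)\psi}_{X_N}^2,\qquad\norm v_W^2=\sum_N\norm{P_Nv}_V^2.
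$$
Multiplication by $\one_J$ is bounded on both, uniformly in $J$. Note also that the $X_N$ norm controls the $p$-variation for $2/p=1-\sigma$.

For a bounded interval $I$, let
$$
 \mathcal D_IF(t)=\int_{I\cap(-\infty,t)}U(t-s)F(s)\,ds.
$$
From \eqref{free} and Minkowski's inequality,
\begin{equation}\label{energy}
 \norm{Ug}_X\lesssim\norm g,\qquad\norm{\mathcal D_IF}_X\lesssim\norm{\one_IF}_1.
\end{equation}
We measure a potential $\phi$ by
$$
 K(\phi;I)=\sup_{\norm\psi_X\le1}\norm{\mathcal D_I(\phi\beta\psi)}_X.
$$
This is a seminorm in $\phi$. It satisfies $K(\phi;J)\lesssim K(\phi;I)$ for $J\subset I$, and
\begin{equation}\label{add}
 |K(\phi;I\cup J)-K(\phi;I)|\le K(\phi;J)\qquad\text{for adjacent $I,J$}.
\end{equation}
By \eqref{energy}, $K(\phi;I)\lesssim|I|\sup|\phi|$. Finally, put
$$
 \mathcal R_I(\psi_1,\psi_2)(t)=i\int_{I\cap(-\infty,t)}e^{is|D|}|D|^{-1/2}\re\ip{\beta\psi_1}{\psi_2}(s)\,ds.
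$$
Then the wave \eqref{chi} is $\chi_I=\Phi\mathcal R_I(\psi,\psi)$.

\begin{theorem}\label{nonlinear}
Uniformly in $I$,
\begin{align}
 \label{K1}K(\Phi v;I)&\lesssim\norm{\one_Iv}_W,\\
 \label{K2}\norm{\mathcal R_I(\psi_1,\psi_2)}_W&\lesssim\norm{\one_I\psi_1}_X\norm{\one_I\psi_2}_X.
\end{align}
Moreover, if $\norm f\le A$ and the free wave $\Phi f$ satisfies \eqref{weak} with $B\le A$, then
\begin{equation}\label{K3}
 K(\Phi f;I)\lesssim A^{1/10}B^{9/10}.
\end{equation}
\end{theorem}

\begin{proof}
Fix $N_0,N_1,N_2$, and let the $v_j$ be supported in $I$ with $\norm{v_j}_V=1$. We first show that
\begin{equation}\label{star}
 |\mathcal T(v_0,v_1,v_2)|\lesssim r^{-\epsilon}\bigl(y^{1/7}+r_2\norm{v_1}_\infty^{1/7}\bigr),\qquad y=y_{N_0,N_2}(v_1).
\end{equation}
By Theorem \ref{tri} we may assume $y<1$. Approximate $v_0,v_2$ as in \eqref{sample}. Passing to a common refinement of the steps gives $|\mathcal T(v_0',v_1,v_2')|\lesssim ny$. By Theorem \ref{tri}, the error is
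$$
 O\bigl(r^{-\epsilon}(n^{-1/6}+r_2\norm{v_1}_\infty^{1/3})\bigr).
$$
The choice $n\sim y^{-6/7}$ proves \eqref{star}. The indices $1,2$ may of course be interchanged.

Now let $z$ be the profile of $P_{N_2}\mathcal D_I(\Phi v_0\,\beta Uv_1)$. Duality, Theorem \ref{tri} and \eqref{star} give
\begin{equation}\label{zV}
 \norm z_V\lesssim r^{-\epsilon}\min\bigl(1,\norm{v_1}_Y^{1/7}\bigr).
\end{equation}
We claim that, for an absolute $c'>0$,
\begin{equation}\label{zY}
 \norm z_Y\lesssim r^{c'}\norm{v_1}_Y^\sigma.
\end{equation}
By Fubini's theorem, $y_{N_0',N_1'}(z)$ is a supremum of quantities $|\mathcal T(v_0,v_1,w)|$ with $w$ as in Theorem \ref{quad}. Similarly, $\norm z_\infty$ is such a supremum with $w=\one_Jh$ and $\norm h\le1$. By \eqref{free}, these last profiles satisfy \eqref{w} with $r'=1$. Apply \eqref{star} first to $v_1$ and then to $w$:
\begin{align*}
 |\mathcal T(v_0,v_1,w)|&\lesssim(rr')^{-\epsilon}(r^{c/392}+r_2)\norm{v_1}_Y^{1/7},\\
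 |\mathcal T(v_0,v_1,w)|&\lesssim(rr')^{-\epsilon}(r^{c/28}+r_1)(r')^{c/28}.
\end{align*}
Take the geometric mean with weights $7\sigma$ and $1-7\sigma$. For small $\epsilon$ the resulting power of $r'$ exceeds $c/56$. The power of $r$ is positive, because at least one of $r_1,r_2$ equals $r^c$. This proves \eqref{zY}.

Combining \eqref{zV} and \eqref{zY}, and removing the normalization, we get
\begin{equation}\label{block}
 \tnorm z\lesssim r^{c''}\norm{v_0}_V\tnorm{v_1}
\end{equation}
for some $c''>0$. By linearity, $\tnorm\cdot$ may be replaced by the $X_N$ norms on both sides. Since $r\le[N_0/N_1]^{1/2}[N_1/N_2]^{1/2}$, Young's inequality sums the frequencies, and \eqref{K1} follows.

For \eqref{K3}, take $v_0=P_{N_0}f$. Theorem \ref{tri2} gives the additional bound $\norm z_V\lesssim r^{-\epsilon}A^\sigma B^{1-\sigma}$. Its geometric mean with \eqref{zV}, with weight $7\sigma$ on the latter, yields
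$$
 \norm z_V\lesssim r^{-\epsilon}A^{8\sigma}B^{1-8\sigma}\norm{v_1}_Y^\sigma.
$$
Together with \eqref{zY}, this gives \eqref{block} with $A^{9\sigma}B^{1-9\sigma}\le A^{1/10}B^{9/10}$ in place of $\norm{v_0}_V$. We sum the frequencies as before.

For \eqref{K2}, take the geometric mean of the two versions of \eqref{star}, each with weight $7\sigma$, and of the bound $|\mathcal T|\lesssim r^{-\epsilon}$. After decreasing $c''$ if necessary, we find
$$
 |\mathcal T(v_0,v_1,v_2)|\lesssim r^{c''}\norm{v_0}_V\tnorm{v_1}\,\tnorm{v_2}.
$$
Duality and summation over the frequencies finish the proof.
\end{proof}

The Duhamel integrals in Theorem \ref{nonlinear} are continuous in $L^2$, since their dyadic pieces are continuous and the sum over $N$ converges uniformly.

Call a potential \emph{admissible} on $[0,T]$ if it is the sum of a bounded function and a function $\Phi v$, where $v\in C([0,T];L^2)$ and $\one_{[0,T)}v\in W$.

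\begin{lemma}\label{short}
If $\phi$ is admissible, then $K(\phi;J)\to0$ as $J\subset[0,T)$ shrinks to a point $t_*\in[0,T]$.
\end{lemma}

\begin{proof}
This is clear for bounded potentials. By density and \eqref{K1}, it then holds for the free wave $\Phi v(t_*)$. The quadratic variation of a continuous element of $V$ over $J$ tends to zero, since otherwise it would be bounded below on infinitely many disjoint intervals. Dominated convergence in $N$ gives $\norm{\one_J(v-v(t_*))}_W\to0$, and we apply \eqref{K1} again.
\end{proof}

\section{Proof of local well-posedness}\label{G}

\subsection{Elimination of the scalar field}

The forward fundamental solutions of $-\square+m^2$ and $-\square$ differ by
$$
 -\frac m{4\pi}\,\frac{J_1(m\sqrt{t^2-|x|^2})}{\sqrt{t^2-|x|^2}}\,\one_{|x|<t},
$$
where $J_1$ is the Bessel function. This kernel is $O(m^2)$. Hence on $I=[0,T)$ the second equation of \eqref{DKG} reads
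\begin{equation}\label{split}
 \phi=\phi^{\mathrm{hom}}+\chi_I+\phi^{\mathrm{tail}},\qquad
 |\phi^{\mathrm{tail}}|\lesssim m^2T\norm{\one_I\psi}_\infty^2.
\end{equation}
Here $\phi^{\mathrm{hom}}$ is the free Klein--Gordon wave with the given data, and $\phi^{\mathrm{tail}}$ is quadratic in $\psi$.

Suppose $\psi\in X$. By \eqref{K2}, $(\chi_I,\partial_t\chi_I)$ is continuous in $\dot H^{1/2}\times\dot H^{-1/2}$. Since $\chi_I(0)=0$, it is also continuous in $H^{1/2}\times H^{-1/2}$. The same is then true of the tail, which solves $(-\square+m^2)\phi^{\mathrm{tail}}=-m^2\chi_I$ with zero data.

We also have $\square(\phi-\chi_I)=m^2\phi$, so the natural profile of $P_{>1}(\phi-\chi_I)$ has derivative in $L^1(I;L^2)$. Thus $P_{>1}\phi$ has a continuous profile in $W$, while $P_{\le1}\phi$ is bounded. This shows that $\phi$ is admissible, and likewise $\phi^{\mathrm{hom}}$. For massless data in $\dot{\mathcal H}$, these conclusions follow directly from \eqref{K2}.

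\subsection{The contraction}

Let $\psi^0=\one_IU\psi_0$. We solve
$$
 \psi=\psi^0+i\one_I\mathcal D_I\bigl((\phi-M)\beta\psi\bigr),
$$
with $\phi$ given by \eqref{split}, in the ball $\norm{\psi-\psi^0}_X\le\eta$. Below, $o(1)$ refers to the limit $T\to0$.

By Lemma \ref{short}, $K(\phi^{\mathrm{hom}}-M;I)=o(1)$. Moreover,
$$
 \norm{\mathcal R_I(\psi^0,\psi')}_W\le o(1)\norm{\psi'}_X.
$$
Indeed, if $\psi_0\in H^1$, the embeddings $H^1\subset L^6$ and $L^{3/2}\subset\dot H^{-1/2}$ bound the left side by $CT\norm{\psi_0}_{H^1}\norm{\psi'}_\infty$. The general case follows by density and \eqref{K2}.

Let $R=1+\norm{\psi_0}$. By Theorem \ref{nonlinear}, the iteration map sends the ball into the concentric ball of radius $o(1)+CR\eta^2$, and its Lipschitz constant is $o(1)+CR\eta$. It is a contraction if we take first $\eta\ll1/R$ and then $T$ small. The same $T$ works for all data in a neighborhood of the given data, so the existence time is uniform on compact sets of data.

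Any solution with $\psi\in X$ has an admissible potential. By Lemma \ref{short} it lies in the ball for small $T$, which gives uniqueness. The iteration map is polynomial in $\psi$ and the data, so the solution depends smoothly on the data. Finally, the data have $k$ derivatives in $\mathcal H$ exactly when their orbit under spatial translations is $C^k$. Since the flow is smooth and commutes with translations, this property persists.

\subsection{Conservation of charge}\label{approx}

Fix $T<T^*$. Let $\psi_n$ solve the linear Dirac equation with the real potential $P_{\le n}\phi-M$ and data $P_{\le n}\psi_0$. Then $\psi_n\in C^1([0,T];H^\infty)$, and
\begin{equation}\label{current}
 \partial_t|\psi_n|^2+\nabla\cdot\ip{\alpha\psi_n}{\psi_n}=0.
\end{equation}
By \eqref{K1}, $K(P_{>n}\phi;[0,T))\to0$. By Lemma \ref{short}, $[0,T)$ splits into finitely many intervals on which $K(\phi-M;\cdot)$ is small. A Neumann series on each of them shows that $\psi_n\to\psi$ in $C([0,T];L^2)$. Hence the charge is conserved, and Theorem \ref{local} is proved.

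\section{Proof of the global results}\label{H}

\subsection{Proof of Theorem \ref{apriori}}

If $\widehat h$ is supported in $|\xi|\le\mu$, then on every sphere
\begin{equation}\label{trace}
 \int_{|x-y|=R}|h(x)|^2\,dS(x)\lesssim\mu\norm h^2.
\end{equation}
Indeed, $|h|^2\lesssim k*|h|^2$ with $k(x)=\mu^3(1+\mu|x|)^{-4}$, and the integral of $k$ over any sphere is $O(\mu)$.

The function $\chi_S(t)\in L^1$ depends continuously on $\psi\in C([0,T];L^2)$. By section \ref{approx} and Fatou's lemma, we may therefore assume that $\psi$ is a classical solution of \eqref{current}. Fix $x$ and let $\omega=(y-x)/|y-x|$. Integrating \eqref{current} over the backward cone with vertex $(t,x)$ gives the flux bound
$$
 2\int_S\int_{|y-x|=t-s}|\Pi(\omega)\psi(s,y)|^2\,dS(y)\,ds\le\norm{\psi_0}^2.
$$
By \eqref{Pi}, $|\ip{\beta\psi}\psi|\le2|\Pi(\omega)\psi||\psi|$. Kirchhoff's formula and the Cauchy--Schwarz inequality now yield
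$$
 |\chi_S(t,x)|^2\lesssim\norm{\psi_0}^2\int_S\frac1{(t-s)^2}\int_{|y-x|=t-s}|\psi(s,y)|^2\,dS(y)\,ds.
$$
Multiply by $|h(x)|^2$, integrate in $x$, and interchange the roles of $x$ and $y$. The theorem follows from \eqref{trace} and conservation of charge.

\subsection{Proof of Theorem \ref{global}}

Assume either that $T^*<\infty$, or that $T^*=\infty$ and we are in the massless case with data in $\dot{\mathcal H}$. All implicit constants in this subsection are absolute, unless stated otherwise.

\subsubsection*{The partition}
Fix a small absolute $\eta>0$. Set $t_0=0$, and for as long as possible choose $t_{j+1}<T^*$ such that
\begin{equation}\label{eta}
 K(\phi-M;I_j)=\eta,\qquad I_j=[t_j,t_{j+1}).
\end{equation}
The left side is continuous in $t_{j+1}$, by \eqref{add} and Lemma \ref{short}. Duhamel's formula, \eqref{energy}, conservation of charge and \eqref{K2} give
\begin{equation}\label{each}
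 \norm{\one_J\psi}_X\lesssim\norm{\psi_0},\qquad
 \norm{\mathcal R_J(\psi,\psi)}_W\lesssim\norm{\psi_0}^2\qquad(J\subset I_j).
\end{equation}

Suppose that the process stops at $t_j$. Then \eqref{each} holds for $J=[t_j,t)$, uniformly in $t<T^*$. Each dyadic piece of the profiles of $\psi$ and of $\chi_{[0,t)}(t)$ then has finite $p$-variation on $[0,T^*)$, for some $p<\infty$. Moreover, the suprema in time of these pieces are square summable. So both profiles converge in $L^2$ as $t\to T^*$.

If $T^*=\infty$, this is the asserted scattering. If $T^*<\infty$, then by \eqref{split} the solution has a limit in the data space and can be continued, which is impossible.

It remains to exclude an infinite sequence $(t_j)$. In that case $t_j\to T^*$, by Lemma \ref{short}.

\subsubsection*{Choice of an interval}
For $j\ge1$, put $h_j=\min(1,\log(t_{j+1}/t_j))$. There exist $i_0\ge1$ and infinitely many $j$ such that
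\begin{equation}\label{pick}
 h_i\ge h_j/2\qquad(i_0\le i\le j).
\end{equation}
If $\liminf h_j=0$, take $i_0=1$ and let $j$ run through the successive minima. If $\liminf h_j=h_*>0$, choose $i_0$ so that $h_i\ge\frac34h_*$ for $i\ge i_0$, and take those $j$ with $h_j\le\frac32h_*$.

On $I_j$ we write
$$
 \phi-M=\phi^\flat+\chi_{[t_{i_0},t_{j+1})},\qquad
 \phi^\flat=\phi^{\mathrm{hom}}-M+\phi^{\mathrm{tail}}+\chi_{[0,t_{i_0})}.
$$
We claim that
\begin{equation}\label{flat}
 K(\phi^\flat;I_j)\to0\qquad(j\to\infty).
\end{equation}
If $T^*<\infty$, the tail is bounded, by \eqref{split} and conservation of charge. Then $\phi^\flat$ is admissible on the closed interval $[0,T^*]$, and Lemma \ref{short} applies.

If $T^*=\infty$, then $\phi^\flat$ is a fixed free wave for $t\ge t_{i_0}$. By \eqref{K1} and density, we may suppose that its data are in $C_c^\infty$. With constants depending on these data, it is then $O(1/t)$ and supported where $|x|=t+O(1)$. By \eqref{trace}, it satisfies \eqref{weak} on $[2^{l/10},2^{(l+1)/10})$ with $B=O(2^{-l/20})$. Summing \eqref{K3} over large $l$ proves \eqref{flat}.

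\subsubsection*{The waves emitted after $t_{i_0}$}
Fix $j$ satisfying \eqref{pick}, and let $h=h_j$. For $n=1,2,4,\dots$, put $s_n=t_je^{-nh}$. Partition $[t_{i_0},t_{j+1})$ into its intersections $S_0$ with $[s_1,t_{j+1})$ and $S_n$ with $[s_{2n},s_n)$.

By \eqref{pick}, $S_0$ meets $O(1)$ of the intervals $I_i$. So \eqref{each} and \eqref{K1} give
$$
 K(\chi_{S_0};I_j)\lesssim\norm{\psi_0}^2.
$$
Likewise $S_n$ meets $O(n)$ of the $I_i$. For $t\ge s_n$, therefore, $\chi_{S_n}$ is a free wave whose profile has norm at most
$$
 A\sim n\norm{\psi_0}^2.
$$
Cover $I_j$ by the intervals
$$
 I^l=[t_je^{lh/10},t_je^{(l+1)h/10}),\qquad l=0,1,\dots.
$$
If $h<1$, ten of them suffice. For $t\in3I^l$ we have $|I^l|\lesssim ht$ and $t/s_n\ge e^{nh/2+lh/10}$. Hence
$$
 |I^l|\int_0^{s_n}\frac{ds}{(t-s)^2}=\frac{|I^l|}t\cdot\frac1{t/s_n-1}\lesssim\frac{e^{-lh/10}}n.
$$
By Theorem \ref{apriori}, $\chi_{S_n}$ satisfies \eqref{weak} on $I^l$ with
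$$
 B\sim n^{-1/2}e^{-lh/20}\norm{\psi_0}^2.
$$
Now \eqref{K3} gives
$$
 K(\chi_{S_n};I^l)\lesssim n^{-7/20}e^{-9lh/200}\norm{\psi_0}^2.
$$
The sum over dyadic $n$ converges. The sum over $l$ is uniformly bounded too, since either it has ten terms or $h=1$.

Combining these bounds with \eqref{eta}, we have shown that
$$
 \eta\le K(\phi^\flat;I_j)+C\norm{\psi_0}^2
$$
for infinitely many $j$, where $C$ is absolute. If $C\varepsilon_0^2<\eta$, this contradicts \eqref{flat}. The proof of Theorem \ref{global} is complete.

\subsection{Proof of Corollary \ref{blowup}}

The solution is smooth for $t<T^*$. By \eqref{current}, the charge in the ball $|y-x|<T^*-t$ decreases to a limit $q(x)$ as $t\to T^*$. Balls around distinct points are eventually disjoint, so $\sum_xq(x)\le\norm{\psi_0}^2$.

Suppose $q(x)<\varepsilon_0^2$. Then at some time $t$, the charge in a ball about $x$ of radius strictly larger than $T^*-t$ is less than $\varepsilon_0^2$. Cut $\psi(t)$ off smoothly inside this ball, leaving it unchanged on a ball whose radius still exceeds $T^*-t$. Keep the scalar data as they are. By Theorems \ref{local} and \ref{global}, the new data have a global smooth solution. By finite speed of propagation for smooth solutions, it extends the original solution to a neighborhood of $(T^*,x)$.

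Thus every singular point has $q(x)\ge\varepsilon_0^2$. If there were no singular points, the solution, whose support stays bounded, would be smooth up to time $T^*$ and could be continued.

\section{Proofs of lemmas}\label{I}

\subsection{Proof of Lemma \ref{envelope}}

Start from \eqref{steps}, and apply \eqref{atoms} to each value $f_J$ of $v^{(l)}$. This produces coefficients $c_{J,\rho}\lesssim1$ with $\sum_{J,\rho}c_{J,\rho}^2\lesssim4^l$. For given $\rho$ and $l'\ge0$, collect those $J$ for which $c_{J,\rho}\sim2^{-l'}$. We obtain
$$
 v=C\sum_{2^{-l}\lesssim\nu}\ \sum_{l',\rho}2^{-l-l'}v_{l,l',\rho},
$$
where $v_{l,l',\rho}$ is an $(n_{l,l',\rho},\rho)$-atom and $\sum_\rho n_{l,l',\rho}\lesssim4^{l+l'}$. The inner sum converges uniformly, since $v^{(l)}$ takes finitely many values. By Young's inequality, the norm in the lemma is at most a constant times
$$
 \sum_{2^{-l}\lesssim\nu}\ \sum_{l'\ge0}2^{-l-l'}4^{(l+l')a}\lesssim\nu^{1-2a}.
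$$
The construction preserves constants, and the pieces may be multiplied by the indicator of any interval containing the support of $v$.

\subsection{Proof of Lemma \ref{wolff}}

Complex conjugation changes the sign of a half-wave but not its directions, so we may take both signs positive. For $\gamma\sim1$ and $3/2\le p\le2$, \cite[Theorem 1.1]{Tao} gives
$$
 \norm{u_1u_2}_{L^p(\R^{1+3})}\lesssim R^C\norm{f_1}\norm{f_2},
$$
after a finite partition of the supports and a bounded Lorentz transformation.

For small $\gamma$, rotate so that the directions are within $O(\gamma)$ of the first axis. The map
$$
 (\tau+\xi^1,\ \tau-\xi^1,\ \xi^2,\ \xi^3)\mapsto
 (\tau+\xi^1,\ \gamma^{-2}(\tau-\xi^1),\ \gamma^{-1}\xi^2,\ \gamma^{-1}\xi^3)
$$
preserves the cone and makes the separation comparable to one. It has determinant $\gamma^{-4}$, and the dual change of variables multiplies the $L^2$ norm of the data of each wave by a factor $\sim\gamma$. The constant therefore becomes $R^C\gamma^{2-4/p}$, which is $R^C\gamma^{-2/5}$ for $p=5/3$.

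The spatial Fourier support of $u_1u_2$ has measure $O(R^C\gamma^2)$. Bernstein's inequality from $L^{5/3}_x$ to $L^2_x$ supplies the remaining factor $R^C\gamma^{1/5}$.

\subsection{Proof of Lemma \ref{slab}}

Parametrize the cone by $a=\tau-\omega\cdot\xi$ and $p=\xi_\perp$. Then
$$
 \tau+\omega\cdot\xi=\frac{|p|^2}a,\qquad\frac{d\xi}{|\xi|}=\frac{da\,dp}{|a|},\qquad|e-\omega|^2=\frac{2|a|}{|\xi|}.
$$
The Fourier transform of $\Phi f$ is thus a measure dominated by $|a|^{-1/2}F_0\,da\,dp$. By \eqref{Pi}, that of $\Pi(-\omega)\beta Ug$ is dominated by $F_1\,da\,dp$. Here $F_0,F_1\ge0$ have norm $O(1)$ in $L^2(da\,dp)$.

Give the output the coordinates $k^\pm=\tau\pm\omega\cdot\xi$ and $k=\xi_\perp$. On $\Sigma(\omega,\theta,L)$,
$$
 |k^-|\lesssim L,\qquad|k|\sim\theta,\qquad\bigl|k^+k^--|k|^2\bigr|\sim\theta^2.
$$
Fix $k^-\neq0$, and write $b=k^--a$. The Fourier transform of $\Pi(-\omega)G$ is dominated by $\int|b|^{-1/2}E_a(k^+,k)\,da$, where
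$$
 E_a=\int F_0(b,k-p)F_1(a,p)\,\delta\Bigl(k^+-\frac{|p|^2}a-\frac{|k-p|^2}b\Bigr)\,dp.
$$
Completing the square,
$$
 \frac{|p|^2}a+\frac{|k-p|^2}b=\frac{k^-}{ab}\Bigl|p-\frac{ak}{k^-}\Bigr|^2+\frac{|k|^2}{k^-}.
$$
So the delta measure is uniformly distributed on a circle of radius $\sim\theta|ab|^{1/2}/|k^-|$, with total mass $\pi|ab|/|k^-|$. Its mass in any square of side $\theta$ is therefore
$$
 \lesssim\min\bigl(|ab|/|k^-|,\ |ab|^{1/2}\bigr)\lesssim|b|.
$$
For the last inequality, use the first entry if $|a|\ge2|b|$ and the second otherwise.

Tile the $p$-plane by such squares. Since $|k|\lesssim\theta$, each square for $p$ interacts with $O(1)$ squares for $k-p$. The Cauchy--Schwarz inequality, first on the circle and then over the squares, gives
$$
 \norm{E_a}_{L^2(dk^+dk)}\lesssim|b|^{1/2}\norm{F_0(b,\cdot)}_{L^2}\norm{F_1(a,\cdot)}_{L^2}
$$
on the region in question. Integrating in $a$ and using the Cauchy--Schwarz inequality once more, we find that the $L^2$ norm on each slice $k^-=\mathrm{const}$ is $O(1)$. Integration over $|k^-|\lesssim L$ proves the lemma.

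\begin{thebibliography}{99}

\bibitem{BH} I. Bejenaru and S. Herr, \emph{On global well-posedness and scattering for the massive Dirac--Klein--Gordon system}, J. Eur. Math. Soc. \textbf{19} (2017), 2445--2467.

\bibitem{Borges} V. Borges, \emph{Modified scattering and asymptotic completeness for a massive Dirac--wave system in dimension three}, arXiv:2611.18854.

\bibitem{CH} T. Candy and S. Herr, \emph{Transference of bilinear restriction estimates to quadratic variation norms and the Dirac--Klein--Gordon system}, Anal. PDE \textbf{11} (2018), 1171--1240.

\bibitem{CH2} T. Candy and S. Herr, \emph{On the Majorana condition for nonlinear Dirac systems}, arXiv:1709.09568.

\bibitem{Chadam} J. Chadam, \emph{Global solutions of the Cauchy problem for the (classical) coupled Maxwell--Dirac equations in one space dimension}, J. Funct. Anal. \textbf{13} (1973), 173--184.

\bibitem{CG} J. Chadam and R. Glassey, \emph{On certain global solutions of the Cauchy problem for the (classical) coupled Klein--Gordon--Dirac equations in one and three space dimensions}, Arch. Rational Mech. Anal. \textbf{54} (1974), 223--237.

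\bibitem{DFS} P. D'Ancona, D. Foschi and S. Selberg, \emph{Null structure and almost optimal local regularity for the Dirac--Klein--Gordon system}, J. Eur. Math. Soc. \textbf{9} (2007), 877--899.

\bibitem{DFS2} P. D'Ancona, D. Foschi and S. Selberg, \emph{Null structure and almost optimal local well-posedness of the Maxwell--Dirac system}, Amer. J. Math. \textbf{132} (2010), 771--839.

\bibitem{EM} D. Eardley and V. Moncrief, \emph{The global existence of Yang--Mills--Higgs fields in 4-dimensional Minkowski space, II}, Comm. Math. Phys. \textbf{83} (1982), 193--212.

\bibitem{FK} D. Foschi and S. Klainerman, \emph{Bilinear space-time estimates for homogeneous wave equations}, Ann. Sci. \'Ecole Norm. Sup. \textbf{33} (2000), 211--274.

\bibitem{GP} A. Gr\"unrock and H. Pecher, \emph{Global solutions for the Dirac--Klein--Gordon system in two space dimensions}, Comm. Partial Differential Equations \textbf{35} (2010), 89--112.

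\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 917--941.

\bibitem{KeT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998), 955--980.

\bibitem{KlT} S. Klainerman and D. Tataru, \emph{On the optimal local regularity for Yang--Mills equations in $\R^{4+1}$}, J. Amer. Math. Soc. \textbf{12} (1999), 93--116.

\bibitem{KoT} H. Koch and D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. \textbf{58} (2005), 217--284.

\bibitem{Ramos} J. Ramos, \emph{A refinement of the Strichartz inequality for the wave equation with applications}, Adv. Math. \textbf{230} (2012), 649--698.

\bibitem{Selberg} S. Selberg, \emph{Anisotropic bilinear $L^2$ estimates related to the 3D wave equation}, arXiv:0804.4302.

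\bibitem{Tao} T. Tao, \emph{Endpoint bilinear restriction theorems for the cone, and some sharp null form estimates}, Math. Z. \textbf{238} (2001), 215--268.

\bibitem{Wang} X. Wang, \emph{On global existence of 3D charge critical Dirac--Klein--Gordon system}, arXiv:1311.6068.

\bibitem{Wolff} T. Wolff, \emph{A sharp bilinear cone restriction estimate}, Ann. of Math. \textbf{153} (2001), 661--698.

\bibitem{Zhang} Q. Zhang, \emph{Global stability of the Dirac--Klein--Gordon system in two and three space dimensions}, arXiv:2303.08278.

\end{thebibliography}

\end{document}
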